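\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hcentering,top=1.5in,total={5.9in,8.2in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tR}{\widetilde{\mathcal{R}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Rat}{Rat}
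\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[The contactomorphism groups of tight lens spaces]{The contactomorphism groups of tight lens spaces\\ and coprime polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the contact mapping class group of every tight contact structure on a lens space, and the homotopy type of its contactomorphism group. Both are read off from an equivalence between the space of tight contact structures and a space of pairs of coprime polynomials. In the virtually overtwisted case the contact mapping class group can be infinite, of arbitrarily large rank. We also find the homotopy type of every component of the space of Legendrian unknots in the standard $3$-sphere.
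\end{abstract}

\maketitle

\section{Introduction}

The contactomorphism group of the standard $S^3$ has the homotopy type of $U(2)$, by Eliashberg \cite{El} and Eliashberg--Mishachev \cite{EM}. For other closed contact $3$-manifolds even the group of components is seldom known. It has been computed for $S^1\times S^2$ \cite{DG,Min}, for overtwisted spheres \cite{Vo}, and for unit cotangent bundles and their fiberwise covers \cite{GM}. Min \cite{Min} computed it for the standard contact structures on lens spaces, where it injects into the smooth mapping class group. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} introduced parametric gluing methods and found the whole homotopy type for $S^1\times S^2$, for standard handlebodies and for Legendrian circle bundles with boundary. Fern\'andez and Min \cite{FM} extended this to Legendrian Seifert fibrations with boundary.

These methods apply when the dividing set on a cutting surface is essentially forced. That fails for meridian disks in a virtually overtwisted solid torus, and so the virtually overtwisted lens spaces have remained out of reach.

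In Theorems~\ref{thm:mcg} and~\ref{thm:homotopy} we treat all tight contact structures on all lens spaces. To a polynomial whose zeros carry signs we associate an explicit contact form, in which each zero contributes a basic slice of its sign. We show that this construction sees the entire space of contact structures. The geometric input is Theorem~\ref{thm:cuts}, which says that a virtually overtwisted solid torus can be cut along a smaller convex torus in a homotopically unique way. It allows an induction on the number of basic slices.

Several tools are borrowed. Cutting families of contact structures down to balls and applying \cite{EM} is the strategy of \cite{FMP}. The surgery and link arguments for complexes of surfaces follow Hatcher and Vogtmann \cite{HV}. Spaces of coprime polynomials, and the device of pushing roots to infinity, come from Segal \cite{Se}. Sign changes between basic slices are also the source of rigidity in the work of Christian and Menke on fillings \cite{CM}.

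\subsection{The contact mapping class group of tight lens spaces}
Contact structures are cooriented and contactomorphisms preserve the coorientation. We put $\Cont_0=\Cont\cap\Diff_0$. Let $L=L(p,q)$, $p>q>0$, be $-p/q$ surgery on the unknot. Write $-p/q=[r_1,\dots,r_m]$ with $r_j\le-2$, and put $d_j=-r_j-2$.

By Giroux \cite{Gi2} and Honda \cite{Ho}, a tight contact structure $\xi$ on $L$ is specified up to isotopy by decompositions $d_j=a_j+b_j$. Here $a_j,b_j\ge0$ count the positive and negative basic slices in the $j$th continued fraction block. A block is \emph{mixed} if $a_j,b_j>0$, \emph{positive} if $a_j>0=b_j$, \emph{negative} if $b_j>0=a_j$, and \emph{empty} otherwise. The structure is \emph{standard} (universally tight) if all $a_j$ or all $b_j$ vanish, and is virtually overtwisted otherwise. After the empty blocks are deleted, a maximal string of consecutive positive blocks is a \emph{positive run}. Negative runs are defined likewise.

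Let $x_0,y_0,\mu_1$ be the standard basis of $\Z^3$, and set
\[
x_j=x_{j-1}+a_j\mu_j,\qquad y_j=y_{j-1}+b_j\mu_j,\qquad \mu_{j+1}=\mu_j+x_j+y_j .
\]
Form a $k\times3$ matrix $\sW(\xi)$ by going along the chain and recording the row
\[
\begin{cases}
b_jx_j+a_jy_{j-1} & \text{for each mixed block } j,\\
y_j & \text{for each positive run, where $j$ is any block of the run},\\
x_j & \text{for each negative run, where $j$ is any block of the run}.
\end{cases}
\]
Put $\sA(\xi)=\coker(\sW(\xi)\colon\Z^3\to\Z^k)$.

By Bonahon \cite{Bo}, $\pi_0\Diff_+(L)$ is generated by $\tau(z_1,z_2)=(\bar z_1,\bar z_2)$ and, when $q^2\equiv1\pmod p$, by $\sigma(z_1,z_2)=(z_2,z_1)$. The first exchanges $a_j$ with $b_j$, and the second reverses the order of the blocks. Let $\sH(\xi)\subset\pi_0\Diff_+(L)$ be the stabilizer of the isotopy class of $\xi$.

\begin{theorem}\label{thm:mcg}
For every tight contact structure $\xi$ on $L$,
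\[
\pi_0\Cont_0(L,\xi)\cong\sA(\xi)\qquad\text{and}\qquad\pi_0\Cont(L,\xi)\cong\sA(\xi)\rtimes\sH(\xi).
\]
The action is induced from $\Z^k$, on which $\tau$ acts by $-1$ and $\sigma$ reverses the coordinates.
\end{theorem}

For standard $\xi$ we have $\sA(\xi)=0$, and we recover the main theorem of \cite{Min}. In general the map to the smooth mapping class group is far from injective.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item On $L(p,1)$ with $a_1,b_1>0$, we have $\pi_0\Cont_0\cong\Z/\gcd(a_1,b_1)$.
\item If $-p/q=[-3,\dots,-3]$ has length $m\ge3$ and the signs alternate, then $\pi_0\Cont_0\cong\Z^{m-3}$.
\item On $L(30,11)$ with $(a_j,b_j)=(1,0),(1,1),(0,1)$, the group $\pi_0\Cont$ is infinite dihedral.
\item A subgroup of finite index in $\pi_0\Cont_0(L,\xi)$ consists of formally trivial classes.
\end{enumerate}
\end{corollary}

Formally trivial contactomorphisms of infinite order were found on connected sums by Fern\'andez and Mu\~noz-Ech\'aniz \cite{FME}. Examples on irreducible tight manifolds were expected in \cite{FM}, and the corollary provides them.

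\subsection{The homotopy type}
Let $\Xi(L,\xi)$ be the space of contact structures isotopic to $\xi$. Let $\tR(\xi)$ be the space of tuples of complex polynomials $(f_j^+,f_j^-)_{1\le j\le m}$ of degrees at most $a_j$ and $b_j$, subject to two conditions.
\begin{itemize}
\item As binary forms of degrees $a_j$ and $b_j$, $f_j^+$ and $f_j^-$ have no common zero on $\C P^1$.
\item The coefficient of $z^{a_j}$ in $f_j^+$ is $f_{j+1}^+(0)$, and that of $z^{b_j}$ in $f_j^-$ is $f_{j+1}^-(0)$.
\end{itemize}
Let $\cR(\xi)$ be its quotient by the action $(f^+,f^-)\mapsto(\lambda f^+,\lambda^{-1}f^-)$ of $\C^*$. Let $I(\xi)$ be the group of orientation preserving isometries of the round $L$ that preserve the isotopy class of $\xi$.

\begin{theorem}\label{thm:homotopy}
For every tight $\xi$ on $L$, the space $\Xi(L,\xi)$ is weakly homotopy equivalent to $\cR(\xi)$. Moreover:
\begin{enumerate}
\item If $\xi$ is virtually overtwisted, then $B\Cont(L,\xi)$ is weakly equivalent to the homotopy quotient $\cR(\xi)_{hI(\xi)}$, for the action described in Section~\ref{sec:forms}.
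\item For the round standard structure $\xi_{std}$, the group of contact isometries includes into $\Cont(L,\xi_{std})$ as a weak equivalence.
\end{enumerate}
\end{theorem}

For standard $\xi$ the space $\cR(\xi)$ is a vector space, unless $q\equiv-1\pmod p$. In that case it is a plane with two origins, weakly equivalent to $S^2$. Overtwisted structures are not considered in this paper.

\subsection{Legendrian unknots}
Let $\Rat_d$ be the space of based rational maps $\C P^1\to\C P^1$ of degree $d$.

\begin{theorem}\label{thm:unknots}
The space of parametrized Legendrian unknots in $(S^3,\xi_{std})$ with $\tb=-1-a-b$ and $\rot=a-b$ is weakly equivalent to $U(2)\times\Rat_{\min(a,b)}$.
\end{theorem}

By \cite{EF} this covers all components. The case $ab=0$ is due to \cite{FMP}. That stabilizations of both signs create additional topology is work of Fern\'andez reported in \cite{FM}.

\section{Background and preliminary results}

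We assume familiarity with convex surfaces and bypasses \cite{Gi1,Ho}.

\subsection{Homotopy theory}
Equivalences and contractibility are meant in the weak sense. A condition imposed \emph{near} a closed set is to hold on a uniform neighborhood over each compact family. We identify a poset with its order complex.

\begin{lemma}[{\cite[Theorem A.3.1]{Lu}}]\label{lem:cover}
Let $U_v\subset X$ be open sets indexed by the vertices of a simplicial complex, and put $U_J=\bigcap_{v\in J}U_v$ for a simplex $J$. If for each $x\in X$ the subcomplex spanned by $\{v:x\in U_v\}$ is contractible, then $\hocolim_JU_J\to X$ is an equivalence.
\end{lemma}

This applies to any open cover, with $J$ running over all nonempty finite sets of indices. We also use \cite[Corollary 1.8]{Qu}: two posets are equivalent if their product contains a downward closed subset whose fibers over both factors are contractible.

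A map is \emph{acyclic} if its homotopy fibers have the homology of a point, or equivalently if it is a homology isomorphism for all local coefficients on the target. Homotopy colimits of acyclic maps are acyclic. An acyclic map whose source has abelian fundamental group is an equivalence \cite{HH}.

The groups $\Diff(S^1\times D^2\text{ rel }\partial)$ and $\Diff(T^2\times I\text{ rel }T^2\times\{1\})$ are contractible \cite{Ha1,Ha2}. The inclusion $\Isom(L)\to\Diff(L)$ is an equivalence \cite{HKMR,BK}.

\subsection{Convex surfaces in families}
By \cite{EM}, the space of tight structures on a ball, with a fixed germ along a convex boundary with connected dividing set, is contractible. The next lemma is the parametric form of Giroux flexibility \cite{Gi1}; compare \cite{GM,FMP}.

\begin{lemma}\label{lem:flex}
Let $S\subset M$ be a closed surface, possibly in $\partial M$, or a properly embedded surface with Legendrian boundary. In the second case fix the contact structure near $\partial M$. On the space of contact structures for which $S$ is convex, passing to the germ along $S$ is a Serre fibration. The space of convex germs is equivalent to the space of cooriented dividing sets.
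\end{lemma}

\begin{proof}
Transverse contact vector fields form a convex set. So, up to contractible choice, $S$ has a neighborhood $(S\times\R,\ker(\beta+g\,dt))$, or half of one if $S\subset\partial M$. For fixed $g$ the contact condition is convex in $\beta$. Functions with the same regular zero set and the same signs differ by a positive factor. This proves the second claim. By Gray's theorem, a homotopy of invariant structures is induced by an $\R$-equivariant isotopy of $S\times\R$. Cutting this isotopy off outside a compact set lifts the homotopy.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $A_\theta$ be infinitely many disjoint properly embedded surfaces in $M$. Let $X$ be a space of contact structures, invariant under isotopies supported in the interior, for which each $A_\theta$ has Legendrian boundary with a standard collar. Put $U_\theta=\{\xi\in X:A_\theta\text{ is convex}\}$. Then $\hocolim_JU_J\to X$ is an equivalence.
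\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover} it suffices to push a family $\xi_x$, $x\in D^k$, into $\bigcup U_\theta$ by an arbitrarily $C^\infty$-small homotopy. Choose $k+1$ of the surfaces, with disjoint neighborhoods. For each of them and each $x$, a small isotopy supported in its neighborhood makes it convex for $\xi_x$ \cite[Proposition 3.1]{Ho}, and hence for nearby parameters. Take a fine cover of $D^k$ by $k+1$ finite collections of open sets, with disjoint closures within each collection. Over each set of the $i$th collection apply one such isotopy for the $i$th surface, and cut it off just outside the set.
\end{proof}

\subsection{Tight solid tori and lens spaces}\label{sec:slopes}
Let $\Lambda$ be the character lattice of $T^2$. We regard $v\in\Lambda$ as an angle function and say that its level curves have \emph{slope} $v$. Choose $\mu_0,\dots,\mu_{m+1}\in\Lambda$ with
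\[
\det(\mu_j,\mu_{j-1})=1,\qquad\mu_{j-1}+\mu_{j+1}=(d_j+2)\mu_j ,
\]
and put $v_j=\mu_{j+1}-\mu_j$. Then $v_j=v_{j-1}+d_j\mu_j$. We obtain $L$ from $T^2\times I$ by collapsing the slope $\nu=-\mu_0$ at one end and $\mu_{m+1}$ at the other. The $j$th \emph{block} consists of the vectors $v_{j-1}+i\mu_j$, $0\le i\le d_j$. These \emph{path slopes} are the interior vertices of the minimal Farey path from $\nu$ to $\mu_{m+1}$.

A solid torus with two dividing curves is described in the same way. Its meridian is $\nu$, and its path ends at the boundary slope $s=v_{l-1}+d\mu_l$. It is \emph{standard} if $s=v_0$. A \emph{layer} is a thickened torus.

A \emph{cut} of a solid torus is a convex torus in the interior that is parallel to the boundary. Cuts are ordered by inclusion of the solid tori they bound. For $w\in\Lambda$ put $n(w)=\det(\nu,w)$, and orient dividing slopes so that $n>0$. The function $n$ increases along the path, and $n(v_0)=1$. We use the following facts \cite{Gi2,Ho}.

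\begin{enumerate}
\item[(F1)] Tight structures on $L$ and on solid tori, and minimally twisting ones on layers between distinct path slopes, are the stacks of basic slices along the path, with arbitrary signs. They are classified, relative to the boundary, by the number of signs of each kind in each block.
\item[(F2)] In a tight solid torus the slopes of cuts move monotonically outward from $\nu$. Every slope strictly between those of two nested cuts occurs between them, on a cut with two dividing curves. A basic slice inside a basic slice has the same sign, the relative Euler class of a slice from $v$ to $v'$ being dual to $\pm(v'-v)$.
\item[(F3)] Consider a bypass attached from inside along a meridional ruling. If there are more than two dividing curves, it removes two of them. Otherwise it moves the slope inward along the Farey edge that ends closest to $\nu$.
\end{enumerate}

A solid torus or layer is \emph{pure} if it does not have basic slices of both signs along its path.

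For a cut $T$, take a Legendrian meridian on $T$ that meets the dividing set minimally, and put
\[
n(T)=-\tb,\qquad n_\pm(T)=\tfrac12(-\tb-1\pm\rot)\ge0 .
\]
If $T$ has $2e$ dividing curves of slope $w$, then $n(T)=e\,n(w)$. We fix orientations so that $n_-$ does not change across positive basic slices. If $n_-(T)=0$, then the dividing set of every convex meridian disk with this boundary cuts off $n(T)$ positive half-disks and has no other components.

\subsection{Pure solid tori and layers}
For solid tori, compare the handlebody results of \cite{FMP}.

\begin{proposition}\label{prop:pure}
For a pure solid torus, and for a pure layer containing at least one basic slice, the space of contact structures isotopic to it relative to the boundary is contractible.
\end{proposition}

\begin{proof}
We may assume that the slices are positive. By Lemma~\ref{lem:flex} we are free to choose the rulings on the boundary. For a solid torus, apply Lemma~\ref{lem:generic} to the meridian disks. Their dividing sets are forced and their complement is a union of tight balls. So each $U_J$ is contractible, and so is the homotopy colimit.

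Let $Y$ be a layer whose path is $v,v+\mu,\dots,s$. Fill its inner boundary with a standard solid torus $N$ of meridian $\nu=v-\mu$. Then $V=N\cup Y$ is a positive solid torus, and $s=nv-c\nu$ with $0<c<n$. Measure slopes by numbers, so that $v$ is $0$ and $s$ is $c/n$. We show that the space $X$ of structures on $Y$, fixed near the boundary, whose union with $N$ is isotopic to $V$ is contractible.

Write $Y=A\times\R/\Z$ with the dividing curves of $\partial N$ vertical, and apply Lemma~\ref{lem:generic} to the annuli $A_\theta$. A convex $A_\theta$ extends to a convex meridian disk of $V$. So its dividing set is the forced one, with one arc dragged through the hole. For $\theta\in\R$ we label these dividing sets by integers $h$, so that the two spanning arcs turn through the angle $2\pi(c\theta-h)/n$ plus a constant. Then $(\theta,h)$ and $(\theta+1,h+c)$ describe the same dividing set.

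Consider consecutive annuli with labels $h,h'$, and put $j=h'-h$. They bound a solid torus $Z\subset Y$, which together with the adjacent part of $N$ forms a ball $B$. If $B$ is tight, it is an invariant neighborhood of its bottom disk. Gluing top to bottom, matching the dividing sets of the two annuli, then gives a tight solid torus of slope $j/n$ with a cut of slope $0$. Hence tightness of $B$ implies $j\ge0$.

The dividing curve of $\partial B$ runs alternately through the $n$ bottom arcs and the $n$ top arcs. The dividing set of $\partial Z$ is obtained by cutting it at one bottom arc and one top arc, and joining the ends along $\partial N$. As $j$ varies, its isotopy class changes only when the chosen top arc passes the chosen bottom arc in this cyclic order. It is therefore constant on $n$ consecutive values of $j$, of which $0$ is the first or the last. For $j=0$ it is the dividing set of an invariant neighborhood of the annulus. Then $Z$ is a standard solid torus, and its tight structure makes $B$ tight. The same follows for all these $n$ values, which must therefore be $0,\dots,n-1$.

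Invariant balls glue to $V$. Thus for $0\le\theta_0<\dots<\theta_k<1$ the space $U_J$ is a disjoint union of contractible spaces, indexed by the tuples $h_0\le\dots\le h_k\le h_0+c$. So $X$ is equivalent to the simplicial complex on $[0,1)\times\Z$ with these simplices. Cover this complex by the subcomplexes $i\le h\le i+c$, $i\in\Z$. Their nonempty intersections are directed posets, and their nerve is that of the cover of $\R$ by the intervals $[i,i+c]$. Hence $X$ is contractible.
\end{proof}

\section{Convex tori in virtually overtwisted solid tori}

In this section the contact structure is fixed and all posets are discrete.

Let $W$ be a tight solid torus with convex boundary and any number of dividing curves. Replace $\partial W$ by any parallel copy in an invariant collar that is in standard form with meridional rulings. A \emph{system} is a nonempty finite set of disjoint bypasses in $W$, attached along arcs of distinct rulings. \emph{Digging} a system $S$ produces a cut, the inner boundary of a thin neighborhood of $\partial W\cup S$.

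Each bypass has a sign, determined by the direction in which its attaching arc crosses the middle dividing curve. A positive half-disk on a convex meridian disk gives a positive bypass. If $T$ is obtained by digging $S$, then
\begin{equation}\label{eq:drop}
n_\pm(T)\le n_\pm(\partial W),\quad\text{with strict inequality for each sign occurring in }S.
\end{equation}
Indeed, a bypass of $S$ destabilizes its ruling with the corresponding sign, and the other bypasses miss the resulting meridian. This meridian of $T$ in turn is minimal or destabilizes to a minimal one \cite{EH}. In particular $n(T)<n(\partial W)$.

\begin{lemma}\label{lem:dig}
Suppose $n(\partial W)\ge2$. Let $\cQ$ be a set of cuts $T$ with $n(T)<n(\partial W)$ that contains every cut obtained by digging. Then $\cQ$ is contractible.
\end{lemma}

\begin{proof}
Any finite subset of $\cQ$ lies inside a standard parallel copy of the boundary, so we may assume $\partial W$ is in standard form. Let $Z$ be either $W$ or the layer outside a cut $T'$ that is in standard form and has $n(T')<n(\partial W)$. Let $\cB(Z)$ be the simplicial complex of systems in $Z$ missing $T'$. We first show that it is contractible.

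For a system $S$, possibly empty, consider the smooth meridian disks of $Z$, respectively spanning annuli, which have boundary on rulings and miss $S$. Let $\cA(S)$ be the complex of disjoint collections of them. Given a finite subcomplex, choose a vertex $A_0$ in general position with respect to its vertices. Each intersection circle cuts off from $A_0$ a disk or an annulus adjacent to $\partial W$. Choose such a piece that is minimal under inclusion, say one cut off by $A$. Replace the corresponding piece of $A$ by it and push the result off $A$. The new surface misses $A$ and all neighbors of $A$ in the subcomplex, and it meets $A_0$ in fewer circles. Repeating this moves the subcomplex into the star of $A_0$. So $\cA(S)$ is contractible.

Let $K\subset\cB(Z)$ be a finite subcomplex. The poset of pairs $(S,J)$, with $S$ a simplex of $K$ and $J$ a simplex of $\cA(S)$, projects to $K$ by an equivalence. Choose a finite subposet carrying a homotopy section, and a finite subcomplex $\cA_0\subset\cA(\emptyset)$ in which its other projection is null-homotopic. Every neighborhood of a surface $A\in\cA_0$ contains a bypass $b(A)$ attached along $\partial A\cap\partial W$. To find it, make $A$ convex and use $\tb\le-2$ or the imbalance principle. Take these neighborhoods so small that they preserve all disjointness among the vertices of $\cA_0$ and $K$. The inclusions $S\subset S\cup b(J)\supset b(J)$ then show that $K$ is null-homotopic in $\cB(Z)$.

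Now relate $T\in\cQ$ to $S\in\cB(W)$ when $S$ lies outside $T$. This relation is downward closed. The fiber over $T$ is a directed union of complexes $\cB(Z)$, with $T'$ a parallel copy of $T$. The fiber over $S$ is directed, because $S$ can be dug along arbitrarily thin neighborhoods. Hence $\cQ\simeq\cB(W)$.
\end{proof}

From now on $V$ is a tight solid torus with two dividing curves of slope $s=v_{l-1}+d\mu_l$, where $d\ge1$.

\begin{lemma}\label{lem:mixed}
Digging a system in $V$ that contains both signs gives a cut with two dividing curves whose slope lies in the last block.
\end{lemma}

\begin{proof}
Put $\mu=\mu_l$. Identify $\partial V$ with $\R^2/\Z^2$ so that the dividing curves are $y=0$ and $y=\frac12$, and curves of slope $\mu$ are vertical. Since $\nu=n(\mu)s-n(s)\mu$, we may take the rulings to have direction $(\epsilon,1)$, where $\epsilon=n(\mu)/n(s)\in(0,1)$. An attaching arc $\gamma$ is a segment of height one, centered at $(x,0)$ or $(x,\frac12)$ according to its sign. Call $x\in\R/\Z$ its position. Closing $\gamma$ up by a horizontal segment of length $\epsilon$ gives a curve $\hat\gamma$ of slope $\mu$. A thin annulus around $\hat\gamma$ meets the dividing set in two spanning arcs, and by (F3) the bypass changes them by a Dehn twist.

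Two arcs of opposite signs overlap when their positions are at distance $\epsilon/2$. If the distance is larger, the two curves $\hat\gamma$ are disjoint, so the two bypasses create no contractible dividing curve. Near the overlapping position one sees four parallel strands, with one arc crossing the first three and the other crossing the last three. For one of the two ways of separating the arcs, the cup made by one bypass and the cap made by the other close up to a contractible curve. This must therefore be what happens at distances less than $\epsilon/2$. By tightness, arcs of opposite signs are at distance greater than $\epsilon/2$.

Choose arcs $\gamma,\gamma'$ of opposite signs with consecutive positions $x<x'$. No arc with the sign of $\gamma$ has its position in $(x,x+\epsilon]$, and no arc of the other sign has its position within $\epsilon/2$ of $x$. So the push-off of $\hat\gamma$ to the right of $\gamma$ misses all attaching arcs. It meets the dividing set twice, both before and after digging.

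By (F2) the new slope $w$ has $\det(w,\mu)>0$. Hence there are two dividing curves and $\det(w,\mu)=1$, that is, $w=v_{l-1}+i\mu$. We have $i<d$ by \eqref{eq:drop}, and $i\ge0$ because $n(v_{l-1}-\mu)=-n(\mu_{l-1})\le0$.
\end{proof}

Call a cut of $V$ \emph{good} if it has two dividing curves and its slope is a path slope other than $s$. Call other cuts \emph{bad}. A good cut is \emph{admissible} if its slope lies in the last block or the layer outside it is pure.

\begin{theorem}\label{thm:cuts}
If $V$ is not pure, then every set $\cC$ of good cuts that contains the admissible ones is contractible.
\end{theorem}

\begin{proof}
Call a cut \emph{positive} if it is reached from $\partial V$ by digging one or more times in succession, always along systems of positive bypasses. Define negative cuts likewise. Let $T$ be positive.

Let $V^+$ be the positive solid torus with the same boundary as $V$. In a solid torus with $n_-=0$ and $n\ge2$, any positive arcs on distinct rulings carry disjoint bypasses, found on disjoint convex meridian disks. By \eqref{eq:drop}, digging preserves $n_-=0$. By induction, the layer outside $T$ is contactomorphic to the layer outside a cut of $V^+$. In particular, $T$ is admissible if it is good.

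Suppose $T$ is bad. Its slope is not $s$, since $n(T)<n(s)$. Its slope does not precede $v_0$, since then the layer outside $T$ would contain the whole path and $V$ would be pure. So it lies in $[v,v')$ for consecutive path slopes $v,v'$. Since $v,v'$ is a basis of $\Lambda$ and $T$ is bad,
\begin{equation}\label{eq:bad}
n(T)>n(v)\ge1 .
\end{equation}

We claim that every bypass inside $T$ along a meridional ruling is positive. Otherwise dig a negative one, and go on digging single bypasses as long as the cut is bad. Farey edges do not cross, so by (F3) and \eqref{eq:drop} we arrive at a good cut $T_0$ of slope $v$, and
\[
n_-(T_0)<n_-(T)\le n_-(\partial V).
\]
By (F2), outside $T$ there are cuts $T_1<T_2$ with two dividing curves and slopes $v+iv'$ and $v'$, for some large $i$. The basic slice between them and the layer outside $T_2$ are positive, since they lie in $V^+$. The basic slice between $T_0$ and $T_2$ contains the former, so it is positive too. Hence $n_-(T_0)=n_-(\partial V)$. This contradiction proves the claim. The same statements hold for negative cuts.

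Let $\cG$ consist of $\cC$ and all bad cuts that are positive or negative. By Lemmas~\ref{lem:dig} and~\ref{lem:mixed}, $\cG$ is contractible. For bad $T\in\cG$, let $\cG_T$ be the set of $T'\in\cG$ inside $T$ with $n(T')<n(T)$. By the claim, \eqref{eq:bad} and Lemma~\ref{lem:dig}, $\cG_T$ is contractible. By \eqref{eq:bad} it contains every member of $\cC$ inside $T$.

Build $\cG$ from $\cC$ by adding the bad cuts in order of increasing $n$. Consider a chain of bad cuts added at the same stage, with innermost member $T$. Its link in the previous stage is a join with $\cG_T$ as a factor, and so is contractible. Attaching the stars of these chains in order of dimension does not change the homotopy type. Thus $\cC\simeq\cG$.
\end{proof}

Let $K\subset L$ be the core of the solid torus with meridian $\mu_{m+1}$. By a cut of $L$ we mean a convex torus $T$ bounding a tubular neighborhood $N_T$ of $K$. We order cuts as in the solid torus $L\setminus K$.

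\begin{proposition}\label{prop:lenscuts}
Let $\xi$ be tight on $L$. The cuts with $N_T$ standard form a contractible poset. If $\xi$ is virtually overtwisted, so do the cuts with two dividing curves, a path slope, and $N_T$ pure.
\end{proposition}

\begin{proof}
Every neighborhood of $K$ contains a standard $N_T$. This is clear if $K$ is Legendrian. Otherwise, near a point where $K$ is transverse, there is a small Legendrian meridian of $K$ with $\tb=-1$. Take a thin tube around $K$ whose boundary contains this meridian, and make the boundary convex. The dividing set meets the meridian twice, so the tube is standard. Hence the first poset is directed, and so is the union $\cG$ of the two posets.

A cut $T\in\cG$ that is not in the second poset has slope $v_m+i\mu_{m+1}$ with $i\ge1$. The complement of $N_T$ is a solid torus that is not pure. Its path is that of $L$ followed by one more block. The members of $\cG$ inside $T$ with smaller slope are good cuts of this solid torus, and they include the admissible ones. By Theorem~\ref{thm:cuts} they form a contractible poset. Adding the cuts $T$ in order of increasing $i$, the link argument above shows that the second poset is equivalent to $\cG$.
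\end{proof}

\section{Signed polynomials and contact forms}

\subsection{Signed sections}
Let $E$ be a chain of projective lines $E_1,\dots,E_m$, each with a coordinate $z$, in which we omit those $E_j$ with $1<j<m$ and $d_j=0$. The point $\infty$ of each line is glued to the point $0$ of the next, forming a \emph{node}.

Over $E_j\setminus\{0,\infty\}$ place $\R\times T^2$, with projection $z=e^{t+i\mu_j}$. The fibers are circles of slope $\mu_j$. Over a node place one torus, with normal coordinate $r$ equal to $-1/|z|$ on the left and $|z|$ on the right. Over the two free ends of $E$ place the two cores. The total space is $L$. A \emph{level} is a circle $|z|=\text{const}$ in some $E_j$, or the torus above it.

A \emph{piece} $\Sigma$ is $E$ itself, a connected part of $E$ bounded by one level (a \emph{cap}) or by two levels (a \emph{band}), or a \emph{sector} of an annulus in some $E_j$. Caps and bands without nodes are \emph{disks} and \emph{annuli}. Up to reversing the chain, a cap contains $0\in E_1$.

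A \emph{signed section} over $\Sigma$ consists of a function $F$ on each component, together with a locally constant sign on the zero set. We require that $F$ be holomorphic, smooth up to $\partial\Sigma$ and nonzero on $\partial\Sigma$. At $\infty\in E_j$ holomorphicity and vanishing refer to $z^{-d_j}F$, and the two values at each node must agree. Nearby sections give nearby zeros the same sign. Call the resulting space $\cR(\Sigma)$.

We count zeros with multiplicity on each component. If $F\equiv0$ on $E_j$, we count $d_j$ zeros there. A section is \emph{pure} if all its zeros have the same sign. The components of $\cR(\Sigma)$ are distinguished by these signed counts and by the winding numbers of $F$ on the boundary.

Separating the zeros by sign factors a section over $E$ as $F=f^+f^-$, uniquely up to the action of $\C^*$. This identifies the components of $\cR(E)$ with the spaces $\cR(\xi)$.

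\subsection{The contact forms}\label{sec:forms}
Over $E_j$ write $\phi=\mu_j$, $\psi=v_{j-1}$ and $z=e^{t+i\phi}$. For a real function $u(z)$ put
\begin{equation}\label{eq:alpha}
\alpha=\re\Big(e^{i\psi}F\,\frac{dz}{z}\Big)+u\,d\psi+d^cu,\qquad d^cu=u_t\,d\phi-u_\phi\,dt .
\end{equation}
The Cauchy--Riemann equations give
\begin{equation}\label{eq:contact}
\alpha\wedge d\alpha=\big(|F|^2+u\Delta u-|\nabla u|^2\big)\,dt\wedge d\phi\wedge d\psi ,
\end{equation}
and $u\Delta u-|\nabla u|^2=u^2\Delta\log|u|$.

Replacing $(\psi,F,u)$ by $(\psi+e\phi,z^{-e}F,|z|^{-e}u)$, for an integer $e$, multiplies $\alpha$ by $|z|^{-e}$. We use $e=d_j$ on the left side of a node and $e=0$ on the right. At the free ends we use $e=-1$ and $e=d_m+1$. With $e=-1$ the form reads $\re(e^{i\psi}F\,dz)+u\,d\psi+d^cu$ in the new variables. This expression makes sense at $z=0$ and is invariant under translations of $z$.

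A \emph{profile} for a signed section is a function $u$ with the following properties, in these normalizations.
\begin{itemize}
\item It vanishes near $\partial\Sigma$ and is smooth at the free ends.
\item Near each node, on both sides, $u=u_0(1+|r|^{1/2})$ for a constant $u_0$.
\item It is nonzero, with the prescribed sign, on the zero set of $F$.
\item The form \eqref{eq:alpha} is positive contact away from the nodes.
\end{itemize}

It remains to join the forms across a node. Let $v$ be the slope common to the two blocks. Let $\mu$ and $\mu+\kappa v$ be the fiber slopes on the two sides, and let $c$ be the value of $F$ at the node. Then $(c,u_0)\ne(0,0)$. On a long interval $[-\ell,\ell]$ fix three functions:
\begin{itemize}
\item $\lambda$, with $0\le\lambda'\le\frac14$, equal to $0$ near $-\ell$ and to $\kappa$ near $\ell$;
\item $\rho$, even, with $\rho''>0$, equal to $e^{|t|/2}$ near the ends;
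\item $\chi$, even, equal to $0$ near $0$ and to $1$ near the ends.
\end{itemize}
For small $\delta>0$, parametrize the \emph{neck} $|r|\le\delta e^\ell$ by $r=\delta\varsigma(t)$, where $\varsigma$ is an odd diffeomorphism equal to $e^t$ near $\ell$. On the neck replace $\alpha$ by
\[
\re\big(e^{iv}G\,(dt+i\eta)\big)+U\,dv+U'\eta ,
\]
where
\[
\eta=d\mu+\lambda\,dv,\qquad G=c+\chi\,(F-c),\qquad U=u_0(1+\delta^{1/2}\rho),
\]
and $F$ is evaluated at $|r|=\delta e^{|t|}$ on the appropriate side. This agrees with \eqref{eq:alpha} near the ends of the neck.

If $G$ is replaced by $c$, the coefficient of $dt\wedge d\mu\wedge dv$ in $\alpha\wedge d\alpha$ is
\[
|c|^2+UU''-U'^2-\lambda'\big(U'-\im(ce^{iv})\big)^2\ \ge\ \tfrac12|c|^2+UU''-\tfrac32U'^2 .
\]
Since $G-c=O(\delta)$ in $C^1$, the true coefficient is at least $\frac12|c|^2+u_0^2\delta^{1/2}\rho''-O(\delta)$. So the form is contact for all small $\delta$, uniformly on compact families.

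A \emph{model} is a signed section together with a profile and a number $\delta$, such that the construction gives a contact form for $\delta$ and for all smaller values. Let $\cM(\Sigma)$ be the space of models.

\begin{lemma}\label{lem:profile}
The projection $\cM(\Sigma)\to\cR(\Sigma)$ is an equivalence.
\end{lemma}

\begin{proof}
Weaken the last condition on a profile to strict subharmonicity of $\log|u|$ along the zero set, away from the nodes. The functions satisfying the weaker conditions form a convex set, because sums of strictly log-subharmonic functions are strictly log-subharmonic. This set is nonempty. Near an isolated zero that is clear. If $F\equiv0$ on $E_j$, take $\log|u|$ to be a strictly convex function of $t$. Its derivative has to increase from $0$, or $-1$ at a free end, to $d_j$, or $d_j+1$ at a free end. This is possible because the empty interior blocks were omitted.

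A function that works for one section works for nearby ones, so partitions of unity give such functions over compact families, relative to any given choice on a subcomplex. By \eqref{eq:contact} all small positive multiples of them are profiles, and scaling down a profile gives a profile. Finally take $\delta$ small.
\end{proof}

Call a contact structure \emph{fibered} over a set $O$ in the smooth part of $E$ if the fibers over $O$ are Legendrian and the projected cooriented line makes one turn along each. Fiberwise diffeomorphisms act simply transitively on such structures. So these structures form a space equivalent to $\Map(O,S^1)$, and we call the corresponding map the \emph{phase}. Off the necks, a model is fibered wherever $u$ vanishes identically, with phase $\arg F$. A level in $E_j$ on which this phase has degree $i$ is convex, with two dividing curves of slope $v_{j-1}+i\mu_j$.

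Consider the contact structures over $\Sigma$ that are fibered near $\partial\Sigma$. Let $\Xi(\Sigma)$ be the union of those components of this space that contain a model. We have constructed a map
\[
\Phi\colon\cM(\Sigma)\to\Xi(\Sigma).
\]
Restriction from $\Xi(\Sigma)$ to germs along the boundary is a Serre fibration, as one sees by cutting off fiberwise diffeomorphisms.

For $\Sigma=E$ and $q\not\equiv-1\pmod p$, the group $\Isom_+(L)$ acts on $\cM(E)$ and $\cR(E)$, and both maps out of $\cM(E)$ are equivariant. Here we choose the neck data symmetrically. The action is as follows.
\begin{itemize}
\item The torus $T^2$ acts on the coefficient of $z^i$ over $E_j$ with weight $v_{j-1}+i\mu_j$.
\item The involution $\tau$, which is $-1$ on $\Lambda$, conjugates the coefficients and reverses the signs.
\item The involution $\sigma$, given by $\mu_j\mapsto-\mu_{m+1-j}$ and $t\mapsto-t$, sends $F$ on $E_j$ to $-z^{d_j}F(1/z)$ on $E_{m+1-j}$ and preserves the signs.
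\end{itemize}
These generate $\Isom_+(L)$ if $q\not\equiv\pm1$. If $q=1$ there is also the action of $U(2)$. In that case \eqref{eq:alpha} is $\re\big(P\,(z_1dz_2-z_2dz_1)\big)+d^c\tilde u$ on $S^3$. Here $P$ is the binary form of degree $p-2$ given by $F$, and $\tilde u$ is a circle-invariant function on $\C^2\setminus0$, homogeneous of degree $p$. This expression is $U(2)$-equivariant.

\subsection{Cutting models}

\begin{lemma}\label{lem:components}
Over $E$, a cap or a band, a model with $a_j$ positive and $b_j$ negative zeros on the $j$th component has $a_j$ positive and $b_j$ negative basic slices in the $j$th block. In particular it is tight, and $\Phi$ is a bijection on components.
\end{lemma}

\begin{proof}
Deform the section to the restriction of a section over a closed chain, with simple zeros on distinct levels. Suppose first that all zeros are positive. The section can then be deformed to $F=0$, with a profile depending only on $t$. This model is $T^2$-invariant, and its slope moves monotonically along the Farey path, so it is the standard structure. Hence the layer between two levels that enclose exactly one zero is a basic slice, and all these slices have the same sign, which we take to be positive. Replacing $(F,u)$ by $(-F,-u)$ reverses the coorientation and the signs of the zeros. So a negative zero gives a negative slice, and the lemma follows from (F1).
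\end{proof}

Let $J$ be a nonempty finite set of levels in $\Sigma$, or of radial arcs if $\Sigma$ is an annulus. It divides $\Sigma$ into pieces $\Sigma_i$. Let $\cR_J$ be the space of sections with no zero on $J$. Let $\cM_J$ be the space of models whose profile vanishes near $J$ and whose necks miss $J$. The proof of Lemma~\ref{lem:profile} shows that $\cM_J\simeq\cR_J$. Let $\Xi_J\subset\Xi(\Sigma)$ consist of the structures that are fibered near $J$ and restrict to elements of the spaces $\Xi(\Sigma_i)$.

\begin{lemma}\label{lem:glue}
The homotopy fiber of $\cM_J\to\Xi_J$ over $\xi$ is the product of the homotopy fibers of the maps $\cM(\Sigma_i)\to\Xi(\Sigma_i)$ over the restrictions of $\xi$.
\end{lemma}

\begin{proof}
Since restriction to the boundary is a fibration, $\Xi_J$ is a union of components of the homotopy fiber product of the $\Xi(\Sigma_i)$ over the phases along $J$. It suffices to show that $\cR_J$ is the corresponding homotopy fiber product of the $\cR(\Sigma_i)$.

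The group of nowhere zero holomorphic functions on $\Sigma$ acts freely on $\cR_J$ and is equivalent to $\Map(\Sigma,S^1)$. The same holds for each $\Sigma_i$, and these mapping spaces glue by homotopy fiber products. So it remains to compare the quotients.

Two sections that differ by units on every $\Sigma_i$ differ by a unit on $\Sigma$, because the units agree along $J$. Conversely, suppose we are given sections over the $\Sigma_i$ whose phases can be matched along $J$. On each component met by $J$, take a Laurent polynomial with the prescribed zeros and winding numbers. Rescale these polynomials, and the given functions on the other components, successively along the chain so that the values at the nodes agree. The result differs from the given sections by units. Thus the quotient of $\cR_J$ is the matching part of the product of the quotients.
\end{proof}

\begin{lemma}\label{lem:purepiece}
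The map $\Phi$ is an equivalence on pure components over a cap, and over a band that contains a node and at least one zero.
\end{lemma}

\begin{proof}
We show that on both sides the boundary phases give an equivalence to $S^1$, respectively $S^1\times S^1$. For $\Xi$ this is Proposition~\ref{prop:pure} together with (F1). For $\cR$, divide by units to reduce to the case where $F$ is a polynomial in $z$, or in $1/z$, on each boundary component, with all roots in $\Sigma$. The leading coefficients of these polynomials record the phases. Keeping them fixed, contract all other coefficients to zero. To do so, multiply the $d$ roots on a boundary component by $\epsilon^{1/d}$ and the remaining coefficients by $\epsilon$, and let $\epsilon\to0$.
\end{proof}

\section{The homotopy type of the space of tight contact structures}

\subsection{Straightening the cuts}
Let $X$ be a component of $\Xi(\Sigma)$, where $\Sigma$ is a cap or $E$. Suppose that for each $\xi\in X$ we have selected a contractible poset of cuts with two dividing curves, by a condition that is open in $\xi$ and invariant under isotopy. Suppose each selected cut has a \emph{label}: a component $E_j$ whose block contains its slope, with $j$ a nondecreasing function of the slope. For a finite set $J$ of levels, let $X_J\subset X$ consist of the structures fibered near $J$ for which each level of $J$ is a selected cut lying over its label.

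\begin{lemma}\label{lem:straight}
The map $\hocolim_JX_J\to X$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\cG$ be the group of compactly supported diffeomorphisms of the open solid torus in which the cuts lie. It is contractible. Let $P$ be the poset of pairs $(T,j)$, where $T$ is a smooth concentric torus and $j$ is a label. Here $(T,j)<(T',j')$ means $T<T'$ and $j\le j'$. Let $U_{(T,j)}\subset X$ be the open set where $T$ is a selected cut with label $j$. Let $X'$ be the union of those $U_{(T,j)}$ with $T$ a level over $E_j$.

On a level with a given slope from its block, fibered germs and convex germs both form spaces equivalent to a circle, on which rotation along the fibers acts with degree one. So by Lemmas~\ref{lem:flex} and~\ref{lem:cover}, $\hocolim X_J\simeq X'$. We must show that $X'\to X$ is an equivalence.

Assign to $(T,j)$ a level $\varrho(T,j)$ over $E_j$ that increases strictly with the volume enclosed by $T$. For a chain $J$ in $P$, let $\cG_J$ be the set of $g\in\cG$ with $g(T)=\varrho(T,j)$ for all $(T,j)\in J$. Restricting successively to the layers, from the outside in, shows that $\cG_J$ is contractible by Hatcher's theorems. By Lemma~\ref{lem:cover}, the projection
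\[
H=\hocolim_J\,(U_J\times\cG_J)\longrightarrow X
\]
is an equivalence. The formula $(\xi,g)\mapsto g_*\xi$ defines a map $a\colon H\to X'$. Since $\cG$ is contractible, $a$ is homotopic in $X$ to the projection. So $a$ is injective on homotopy groups.

Let $H_0\subset H$ be the part where the tori are levels over their labels and $g$ merely reparametrizes the levels within each component. Such $g$ form convex sets and preserve $X'$. Hence the projection $H_0\to X'$ is an equivalence and is homotopic to $a|_{H_0}$. So $a$ is an equivalence, and therefore $X'\to X$ is one.
\end{proof}

By Lemma~\ref{lem:components}, whether a level without zeros is a selected cut of a model depends only on how the zeros are distributed. Suppose that
\begin{equation}\label{eq:covers}
\begin{gathered}
\text{every section in the component corresponding to $X$ has a level}\\
\text{without zeros that is a selected cut lying over its label.}
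\end{gathered}
\end{equation}
Then the same levels define an open cover of this component. By Lemma~\ref{lem:cover}, $\Phi$ is equivalent over $X$ to the homotopy colimit of the maps $\cM_J\to\Xi_J$ over the components $X_J$. We call this the \emph{resolution by levels}.

\subsection{Disks and annuli}

\begin{proposition}\label{prop:planar}
The map $\Phi$ is acyclic for disks, sectors and annuli.
\end{proposition}

\begin{proof}
For pieces $\Sigma'\subset\Sigma$ without nodes, let $\Xi[\Sigma']\subset\Xi(\Sigma)$ consist of the structures fibered outside the interior of $\Sigma'$. Let $\cM[\Sigma']$ consist of the models whose profile is supported in that interior. If the inclusion of interiors $\Sigma'\subset\Sigma''$ is isotopic to a diffeomorphism, then $\Xi[\Sigma']\to\Xi[\Sigma'']$ and $\cM[\Sigma']\to\cM[\Sigma'']$ are equivalences. To see this, compress by an isotopy of the base, applied to the contact structures and to the zeros respectively. By translation invariance, the case of a sector is therefore equivalent to that of a disk. We induct on the number $d$ of zeros.

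\smallskip
\emph{Annuli.} Assume the result for disks with at most $d$ zeros, and let $\xi$ lie in a component of $\Xi(A)$ with $d$ zeros, where $A$ is an annulus. The fiber slope is not among the slopes of this minimally twisting layer. So every Legendrian curve isotopic to a fiber has negative twisting.

It follows that a convex surface over a radial arc has as dividing set two spanning arcs, since otherwise Legendrian realization gives a fiber of twisting zero. By Lemma~\ref{lem:flex}, the condition that such surfaces be convex can be replaced by the condition that $\xi$ be fibered near them.

Let $d'$ be the degree of the phase around one of the resulting sectors. If $d'=-1$, the dividing curves of the solid torus over the sector are meridians. If $d'<-1$, then (F2) gives a fiber of twisting zero. So $d'\ge0$. By (F1) and Lemma~\ref{lem:components}, the restriction of $\xi$ lies in the space $\Xi$ of the sector. The degrees $d'$ add up to $d$.

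By Lemmas~\ref{lem:generic} and~\ref{lem:cover}, $\Phi$ is the homotopy colimit of the maps $\cM_J\to\Xi_J$ over finite sets $J$ of radial arcs. These maps are acyclic by Lemma~\ref{lem:glue}.

\smallskip
\emph{Disks.} Assume the result for fewer than $d$ zeros, and consider a component of $\Xi(D)$ with $d$ zeros, where $D$ is a disk. If it is pure, Lemma~\ref{lem:purepiece} applies. This includes $d=0$, and shows that over a piece without zeros the fibered structures form a subspace equivalent to the whole.

Suppose the component is mixed, and fix a local system on it. For $\Sigma'\subset D$, let $h_*(\Sigma')$ be the homology, with these coefficients, of the mapping cone of $\cM[\Sigma']\to\Xi[\Sigma']$ over this component. We must show that $h_*(D)=0$. Let $A\subset D$ be an annulus containing $\partial D$. We compute $h_*(A)$ in two ways.

First select the admissible cuts, which form a contractible poset by Theorem~\ref{thm:cuts}. Since both signs occur, some zero is different from $0$, and a level just inside the outermost zero verifies \eqref{eq:covers}. Consider the resolution by levels. By Lemma~\ref{lem:glue} and induction, the components of $X_J$ in which two different pieces contain zeros contribute nothing to the relative homology. The outermost annulus $A_J$ always contains a zero. So $J$ contributes exactly $h_*(A_J)$. All maps between these groups are isomorphisms, and the poset of sets $J$ is contractible. Therefore
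\begin{equation}\label{eq:iso}
h_*(A)\longrightarrow h_*(D)\quad\text{is an isomorphism.}
\end{equation}

Next resolve $A$ by radial arcs, as above. By induction only the components with all $d$ zeros in a single sector $Q$ contribute. So $J$ contributes $\bigoplus_Qh_*(Q)$, and each $h_*(Q)\to h_*(D)$ is an isomorphism. Identify the sectors with the components of $S^1\setminus J$. By Lemma~\ref{lem:cover},
\[
\hocolim_J\pi_0(S^1\setminus J)\simeq\hocolim_J(S^1\setminus J)\simeq S^1 .
\]
The spectral sequence of the homotopy colimit thus has $E^2_{ij}=H_i(S^1;h_j(D))$, with constant coefficients. It gives exact sequences
\[
0\to h_j(D)\to h_j(A)\to h_{j-1}(D)\to0 .
\]
The first map is induced by the inclusion of a sector, so its composite with \eqref{eq:iso} is the identity. It is therefore an isomorphism, and $h_{j-1}(D)=0$ for all $j$.
\end{proof}

\subsection{Solid tori and lens spaces}

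\begin{proposition}\label{prop:caps}
The map $\Phi$ is acyclic for all caps, and on pure components over bands.
\end{proposition}

\begin{proof}
For bands, the only case not yet covered is a band with a node and no zeros. There the phase on one boundary circle is an equivalence to $S^1$ on both sides. For $\cR$ this is clear. For $\Xi$, Lemma~\ref{lem:flex} reduces it to the case of an annulus without zeros.

For caps we induct on the number of zeros plus the number of components. We may assume that the cap has a node and is not pure. Let its last component be a disk in $E_l$ with $d$ zeros. We use the resolution by levels.

By the \emph{first label} of a slope we mean the first component whose block contains it. Suppose a level of a section has no zeros and does not lie over the first label of its slope. Then no zeros lie between it and the preceding node, so it can be moved across that node. Hence, when first labels are used, it is enough in \eqref{eq:covers} to find any level that is a selected cut.

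If $d=0$, select the cuts with two dividing curves and the boundary slope, with first labels. They form a directed poset, and \eqref{eq:covers} holds. The pieces are a cap with fewer components and bands without zeros.

If the last block is mixed, select the admissible cuts, all with label $E_l$. They form a contractible poset by Theorem~\ref{thm:cuts}. Some zero on the last component is not the node, and a level just inside the outermost zero verifies \eqref{eq:covers}. The pieces are a cap with fewer zeros and annuli.

If the last block is positive or negative, select the admissible cuts, with first labels. Take the outermost connected component of the zero set of a section. Since the section is not pure, there is a level without zeros just inside it. All zeros outside this level have the same sign, which verifies \eqref{eq:covers}. The pieces are a cap with fewer zeros and pure bands.

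In each case Lemma~\ref{lem:glue} and induction show that the maps in the resolution are acyclic.
\end{proof}

Let $\Div_{a,b}(O)$ be the space of pairs of disjoint effective divisors of degrees $a$ and $b$ in a surface $O$.

\begin{lemma}\label{lem:pi1}
We have $\pi_1\tR(\xi)\cong\Z^k$. The isomorphism is given by the winding numbers of the resultant of $f_j^+$ and $f_j^-$ for each mixed block, of the constant $f_j^-$ for each positive run, and of the constant $f_j^+$ for each negative run.
\end{lemma}

\begin{proof}
If all blocks are empty, then $\tR=\C^2\setminus0$ and $k=0$. Otherwise $\tR$ is the complement, in a vector space, of the $k$ distinct irreducible hypersurfaces listed. So $H_1=\Z^k$, and it remains to show that $\pi_1$ is abelian.

The open subset where no $f_j^\pm$ vanishes at $0$ or $\infty$ is
\[
(\C^*)^2\times\prod_j\Div_{a_j,b_j}(\C^*),
\]
and its fundamental group surjects onto $\pi_1\tR$. It suffices to show that each $G_j=\pi_1\Div_{a_j,b_j}(\C^*)$ has abelian image. If the block is not mixed, then $G_j$ is cyclic.

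For a mixed block, $G_j$ is a quotient of the two-colored braid group of $\C^*$ in which half twists between points of equal sign become trivial. Conjugation by such half twists identifies the standard pure braid generators of the same color type. So $G_j$ is generated by the image of the pure braid group $P_3$ on $0$, one positive root and one negative root. The group $P_3$ is generated by its center and the loops $\theta_+$ and $\theta_-$ that take these roots around $0$. Thus it suffices to show that the image of one of $\theta_\pm$ commutes with the image of $G_j$.

Suppose, by symmetry, that the preceding nonempty block has a positive slice, or that there is no such block. Place the positive root nearest to $0$. A generic point of the hyperplane $f_j^+(0)=0$ then belongs to $\tR$, so a meridian of this hyperplane is trivial in $\pi_1\tR$. This meridian is the product of $\theta_+$ with loops from the other factors. Hence the image of $\theta_+$ commutes with the image of $G_j$.
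\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
Suppose first that $\xi$ is virtually overtwisted. Select the second poset of Proposition~\ref{prop:lenscuts}, with first labels. Given a section, take the last component on which $F\not\equiv0$, and a level there close to $\infty$. The zero set beyond this level is empty or connected, which verifies \eqref{eq:covers}. The pieces of the resolution are two caps and pure bands. So $\Phi\colon\cM(E)\to\Xi(E)$ is acyclic over $\Xi(L,\xi)$.

By Lemma~\ref{lem:pi1}, $\pi_1\cR(\xi)$ is abelian, so $\Phi$ is an equivalence there. By Gray's theorem, $B\Cont(L,\xi)$ is the homotopy quotient of $\Xi(L,\xi)$ by the group of diffeomorphisms preserving it. That group is equivalent to $I(\xi)$, and equivariance gives (1).

Now let $\xi$ be standard. Extend the chain by a line $E_{m+1}$ with fiber slope $\mu_{m+1}$, and remove its point $\infty$. The manifold over the extended chain is $L\setminus K$. Apply Lemma~\ref{lem:straight} to the cuts with $N_T$ standard, all labeled by $E_{m+1}$. It gives $\Xi(L,\xi)\simeq\hocolim X_J$.

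Let $\Sigma_J$ be the cap ending at the outermost level of $J$. By Proposition~\ref{prop:pure} and (F1), restriction is a fibration with contractible fibers from $X_J$ onto those components of $\Xi_J(\Sigma_J)$ whose first $m$ blocks have the signs of $\xi$. Let $Y_J$ be the space of models in $\cM_J(\Sigma_J)$ together with an extension of their contact structure to an element of $X_J$. By Lemma~\ref{lem:glue} and Propositions~\ref{prop:planar} and~\ref{prop:caps}, the map $Y_J\to X_J$ is acyclic. Also $Y_J$ is equivalent to the union $\cR'_J$ of the corresponding components of $\cR_J(\Sigma_J)$. Both maps are natural in $J$.

Let $Z$ be the space of elements of $\tR(\xi)$ extended over $E_{m+1}$ by a pair of nonzero polynomials of arbitrary degree, with matching values at the node. It is the complement of a subset of infinite codimension in $\tR(\xi)\times\C^\infty\times\C^\infty$, so $Z\simeq\tR(\xi)$. For a level in $E_{m+1}$, consider the open subset of $Z$ where the two polynomials have no zero on it and no common zero inside it. These sets cover $Z$. Let $Z_J$ be their intersections. The map $Z_J/\C^*\to\cR'_J$ is an equivalence, as one sees by dividing out units and pushing the roots outside $\Sigma_J$ to infinity. Hence there is an acyclic map
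\[
\cR(\xi)\simeq\hocolim_JY_J\longrightarrow\Xi(L,\xi).
\]
It is an equivalence because $\cR(\xi)$ is simply connected.

If $q\not\equiv-1\pmod p$, then $\Xi(L,\xi_{std})$ is contractible and $I(\xi_{std})$ preserves $\xi_{std}$ itself, which proves (2). If $q\equiv-1$, then $\Xi(L,\xi_{std})\simeq S^2$. The orbit of $\xi_{std}$ under $\Isom_+(L)$ is the sphere of structures coming from the hyperk\"ahler complex structures on $\C^2$. Evaluation of the coorientation at a point retracts $\Xi(L,\xi_{std})$ onto this orbit, so the inclusion of the orbit is an equivalence. Comparing the fibrations of $\Isom_+$ over the orbit and of $\Diff_+$ over $\Xi(L,\xi_{std})$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unknots}]
The complement $V$ of a standard neighborhood of the unknot has a single block, with $a$ slices of one sign and $b$ of the other. Take homotopy fibers over the boundary phase in Proposition~\ref{prop:planar}. We get an acyclic map from $\Div_{a,b}(\C)$ to the space $\Xi_V$ of structures on $V$ isotopic to the given one relative to the boundary. Division with remainder makes $\Div_{a,b}(\C)$ a vector bundle over $\Rat_{\min(a,b)}$, whose fundamental group is cyclic \cite{Se}. So $\Xi_V\simeq\Rat_{\min(a,b)}$.

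Since $\Diff(V\text{ rel }\partial)$ is contractible, $\Xi_V\simeq B\Cont(V\text{ rel }\partial)$. As in \cite{FMP,FM}, the space of Legendrian embeddings is equivalent to the product of $U(2)$ with the space of those having a prescribed initial point and tangent vector. The contactomorphisms of $S^3$ fixing this vector form a contractible group \cite{EM}. It acts transitively on the latter space, with stabilizer equivalent to $\Cont(V\text{ rel }\partial)$. Hence that space is equivalent to $\Xi_V$.
\end{proof}

\section{The contact mapping class group of tight lens spaces}

\begin{proof}[Proof of Theorem~\ref{thm:mcg}]
For standard $\xi$ the space $\Xi(L,\xi)$ is simply connected, so $\pi_0\Cont_0$ is trivial. The matrix $\sW(\xi)$ has no rows or one primitive row, so the theorem holds. Let $\xi$ be virtually overtwisted. Gray's fibration gives
\[
\pi_0\Cont_0(L,\xi)=\coker\big(\pi_1\Diff_0(L)\to\pi_1\Xi(L,\xi)\big).
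\]
The torus $T^2$ is a maximal torus of $\Isom_0(L)$, so $\pi_1T^2\to\pi_1\Diff_0(L)$ is onto.

The action of $T^2$ on $\cR(\xi)$ lifts to an action on $\tR(\xi)$ of a $3$-torus, which contains the circle of the $\C^*$-action. Its character lattice has basis $x_0,y_0,\mu_1$, where $x_0$ and $y_0$ are the weights of $f_1^+(0)$ and $f_1^-(0)$, and $x_0+y_0=v_0$. The coefficients of $z^i$ in $f_j^+$ and $f_j^-$ have weights $x_{j-1}+i\mu_j$ and $y_{j-1}+i\mu_j$. The identities $x_j+y_j=v_j=\mu_{j+1}-\mu_j$ give the recursion of the introduction.

The resultant contains the monomial made of the $b_j$th power of the top coefficient of $f_j^+$ and the $a_j$th power of $f_j^-(0)$. So it has weight $b_jx_j+a_jy_{j-1}$. Thus the weights of the $k$ functions in Lemma~\ref{lem:pi1} are the rows of $\sW(\xi)$, and the cokernel is $\sA(\xi)$.

We obtain an extension
\[
1\to\sA(\xi)\to\pi_1\big(\cR(\xi)_{hI(\xi)}\big)\to\sH(\xi)\to1 .
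\]
The map $\sigma$ is holomorphic and reverses the order of the hypersurfaces, while $\tau$ is antiholomorphic and keeps their order. This gives the stated action. It remains to split the extension.

If $\sH(\xi)$ has order two, it suffices to find a signed section fixed by the involution that generates it. For $\tau$ we have $a_j=b_j$. Take $F=(1+z^2)^{a_j}$ on $E_j$, with the positive zeros at $i$.

For $\sigma$ and $\sigma\tau$ it is enough to choose invariant data at the middle of the chain, extend generically to one side, and reflect. If the middle is a node, give $F$ the value $i$ there for $\sigma\tau$. For $\sigma$, give it the value $0$, with a sign that occurs in the adjacent block. If the middle is a component, then for $\sigma\tau$ take zeros of opposite signs at points $z$ and $1/\bar z$, and adjust $F$ by a constant. For $\sigma$ we need $F(z)=-z^{d_j}F(1/z)$. Place a zero at $1$, and one at $-1$ if $d_j$ is even. Choose their signs so that an even number of zeros of each sign remains, and place those in pairs $z,1/z$.

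If $\sH(\xi)$ has order four, then $a_j=b_j$ for all $j$ and $I(\xi)=T^2\rtimes\langle\sigma,\tau\rangle$. The resultants $R_j$ descend to an equivariant map $\cR(\xi)\to(\C^*)^k$ that is an isomorphism on $\pi_1$. So it suffices to find a fixed point in $(\C^*)^k$. The involution $\sigma$ reverses both polynomials and negates one, and each of these operations contributes $(-1)^{a_j}$. So $\sigma$ acts by $R_j\mapsto R_{m+1-j}$. The involution $\tau$ acts by $R_j\mapsto(-1)^{a_j}\bar R_j$. The point $R_j=i^{a_j}$ is fixed by both.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In (1) the only row is $(b_1,a_1,a_1b_1)$. In (2) there are $m$ rows. Starting with a positive block, the first three are $(0,1,0)$, $(1,0,1)$, $(1,2,2)$, and they have determinant $-1$.

In (3), $-30/11=[-3,-4,-3]$, and the rows are $(0,1,0)$, $(2,2,3)$, $(2,1,3)$. The map $(n_1,n_2,n_3)\mapsto n_1-n_2+n_3$ identifies $\sA(\xi)$ with $\Z$. The group $\sH(\xi)$ is generated by $\sigma\tau$, which acts by $-1$.

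For (4), the fundamental group of each component of the space of cooriented plane fields on $L$ is finite, because the groups $H^i(L;\pi_{i+1}S^2)$ are finite. So a subgroup of finite index in $\pi_1\Xi(L,\xi)$ consists of loops that are null-homotopic as loops of plane fields. The corresponding contactomorphisms are formally trivial.
\end{proof}

\end{document}
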